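\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}[section]
\newcommand{\APS}{\mathsf{APS}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\title{Optimal Guarantees for Allocating Indivisible Goods\\ to Asymmetric XOS Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study agents with \emph{unequal claims} and fractionally subadditive (XOS) valuations, and determine how much of every claim a single allocation can honor, up to one good. Our main result concerns arbitrary claims. Every lottery over allocations, and more generally every solution of the configuration LP, can be replaced by a deterministic allocation that gives \emph{every} agent $1/4$ of her expected value, up to one good. The constant $1/4$ is optimal. If each good has load at most $\sigma$, the optimal constant is exactly $1/(1+\sqrt\sigma)^2$. The proof uses the Marcus--Spielman--Srivastava solution of the Kadison--Singer problem.

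Our second result concerns the AnyPrice share with arbitrary entitlements. Here the optimal constant, up to one good, is $1/2$, and a simple bidding procedure attains it. The procedure also delivers half of every feasible share, up to one good. Both constants remain optimal when all goods are arbitrarily small.
\end{abstract}

\section{Introduction}
When agents have unequal rights to a set of goods, a lottery can respect those rights in expectation. The agents, however, must live with one outcome. How much of what a lottery promises can be delivered to all of them at once?

Farhadi \emph{et al.}~\cite{FGH} posed a version of this question for additive valuations. They introduced the weighted maximin share and proved that $1/n$ is its best possible approximation. They then obtained positive results when no single good is too valuable. One of their tools was the rounding theorem of Bez\'akov\'a and Dani~\cite{BD}: an additive agent can be given her entire fractional value, up to one good. For submodular valuations, the rounding of Chekuri \emph{et al.}~\cite{CKKM} preserves the multilinear value up to one good, and hence a $1-1/e$ fraction of the expected value.

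For XOS valuations such arguments break down, because fractions of different bundles do not add up. Feige's rounding~\cite{Feige09} preserves a $1-1/e$ fraction of each value, but only in expectation. The closest guarantee for all agents that we know of is due to Bamas, Garg and Rohwedder~\cite{BGR}. It loses a factor $O(\log\log n)$, for agents who want a large fraction of one of their hyperedges.

A second line of work keeps the entitlements and changes the benchmark. Babaioff, Ezra and Feige~\cite{BEF} introduced the AnyPrice share (APS) and guaranteed $3/5$ of it to additive agents. Babaioff and Feige~\cite{BF} showed that additive agents can receive half of \emph{every} feasible share. For XOS valuations, Feige and Grinberg~\cite{FG} guarantee $1/6$ of the APS under arbitrary entitlements. Li and Sun~\cite{LS} guarantee $5/16$ of the maximin share under equal entitlements. The ratio $1/2$ is known for the APS when marginal values are binary~\cite{CLLZ}.

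We find the optimal constant for both questions, up to one good. In Section~\ref{sec:quarter} we show that it is $1/4$ for arbitrary fractional allocations. The main idea is to represent a bundle by the vector of \emph{square roots} of its item values. A choice of bundles whose Gram matrix has small norm can be shared fairly, and the theorem of Marcus, Spielman and Srivastava~\cite{MSS} supplies such a choice. A recursive counterexample matches the resulting bound for every load. As a consequence, we obtain an approximate core allocation for arbitrary entitlements.

In Section~\ref{sec:half} we show that the constant for the APS is $1/2$. The exponential potential used there, and its marginal identity (Lemma~\ref{lem:marginal}), are due to Li and Sun~\cite{LS}, who use them for equal entitlements. We add the treatment of entitlements, the stronger benchmark, and the matching example with small goods.

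The qualification ``up to one good'' cannot be dropped from the first result: consider two agents and one good. It might be removable from the second. We do not prove this, and with large goods our results do not improve the known purely multiplicative ratios.

\subsection{Our Model}
There are $n\ge2$ agents and a set $\M$ of $m$ goods. Agent $i$ has an entitlement $e_i>0$, with $\sum_i e_i=1$, and a monotone valuation $V_i$ with $V_i(\emptyset)=0$. For a vector $w$, write $w(S)=\sum_{j\in S}w_j$. A \emph{clause} of $V_i$ is a vector $w\ge0$ with $w(T)\le V_i(T)$ for all $T$. We assume that $V_i$ is \emph{XOS}: each set $S$ has a \emph{supporting clause}, which vanishes outside $S$ and satisfies $w(S)=V_i(S)$. We fix one for every agent and set. Additive and monotone submodular valuations are XOS.

An \emph{allocation} consists of disjoint sets $A_1,\dots,A_n$. The value of a set \emph{up to one good} is
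\[
V_i^+(A)=\max_{j\in\M}V_i(A\cup\{j\}).
\]
A \emph{fractional allocation} consists of numbers $x_{i,S}\ge0$ with $\sum_S x_{i,S}\le1$ for each $i$. The \emph{load} of good $j$ and the \emph{expected value} of agent $i$ are
\[
\ell_j=\sum_i\sum_{S\ni j}x_{i,S},\qquad \mu_i=\sum_S x_{i,S}V_i(S).
\]
The load of $x$ is $\max_j\ell_j$. Fractional allocations of load at most one are the solutions of the configuration LP. They include those induced by lotteries over allocations.

For $c>0$, the AnyPrice share~\cite{BEF} is the value that an agent can afford with a $c$ fraction of the money, whatever the prices:
\[
\APS_i(c)=\min_{p\ge0}\ \max\{V_i(S):p(S)\le c\,p(\M)\}.
\]

\begin{example}
Split the goods into $n$ blocks of size $H$, and let $V_i(A)$ be the largest number of goods that $A$ contains from one block. A uniformly random block is worth $H$ and contains each good with probability $1/n$. Yet a set containing a $1/n$ fraction of each block is worth only $H/n$. Rounding must therefore commit the agent to a bundle.
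\end{example}

Once each agent is committed to a clause, a standard argument finishes the job. A \emph{division} is an array $y_{ij}\ge0$ with $\sum_i y_{ij}\le1$ for every good $j$.

\begin{lemma}[cf.~\cite{BD}]\label{lem:round}
Given a clause $w_i$ of each agent and a division $y$, there is an allocation with $V_i^+(A_i)\ge\sum_j w_{ij}y_{ij}$ for all $i$.
\end{lemma}
\begin{proof}
Among divisions that give every agent at least these sums, take one of minimal support. View its support as a bipartite graph of agents and goods.

Suppose that the graph has a cycle with $k$ agents and $k$ goods. There is a nonzero perturbation of its $2k$ edges that preserves the total of each good and the sums of $k-1$ of the agents. Choose its sign so that the last agent does not lose. Some edge decreases, and moving until an edge vanishes contradicts minimality.

The graph is therefore a forest. Root each nontrivial tree at an agent and give each good to its parent. Every agent receives all her neighbors, except possibly her own parent.
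\end{proof}

\section{A Tight $1/4$ Bound for Arbitrary Claims}\label{sec:quarter}
We begin with the counterexample and then show that it is the worst case. The recursive forcing is in the spirit of the constructions of Szab\'o and Tardos~\cite{ST} for independent transversals.

\begin{theorem}\label{thm:cex}
Let $\sigma,\beta>0$ and $\alpha>1/(1+\sqrt\sigma)^2$. There are XOS valuations, with every good worth at most $\beta$, and a fractional allocation of load at most $\sigma$ with all $\mu_i=1$, such that no allocation has $V_i^+(A_i)\ge\alpha$ for all $i$. For $\sigma=1$, the fractional allocation is induced by a lottery.
\end{theorem}
\begin{proof}
Choose $K$ with $1/\alpha<K<(1+\sqrt\sigma)^2$, and put $2\eta=(1+\sqrt\sigma)^2-K$. The goods form disjoint blocks of $H$ goods each, where $H$ is chosen last. Each agent has finitely many \emph{options} $(B,s)$, consisting of distinct blocks $B$ and \emph{sizes} $s>0$. Her valuation is
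\[
V_i(A)=\max_{(B,s)}\frac{|A\cap B|}{sH},
\]
which is XOS. The fractional allocation will assign only whole blocks.

Call an agent \emph{served} if her value exceeds $1/K$. A served agent holds more than an $s/K$ fraction of $B$ for some option $(B,s)$. Fix such an option and say that she is served at $B$. Then
\begin{equation}\label{eq:capacity}
\text{the agents served at any one block have total size less than }K.
\end{equation}

An \emph{$L$-gadget} is a finite instance with a distinguished \emph{root} block and a fractional allocation, satisfying two conditions.
\begin{enumerate}
\item All expected values equal one, all loads are at most $\sigma$, and the loads in the root are strictly less than $\sigma$.
\item Whenever all its agents are served, those served at the root have total size at least $L$.
\end{enumerate}
One block with no agents is a $0$-gadget.

Suppose we have an $L$-gadget with $T:=K-L>1$. We build an $(L+\eta)$-gadget. By the inequality of arithmetic and geometric means,
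\[
T+\frac{\sigma T}{T-1}=1+\sigma+(T-1)+\frac{\sigma}{T-1}\ge(1+\sqrt\sigma)^2.
\]
Hence $L+\eta<\sigma T/(T-1)$. For a large integer $r$, the numbers
\[
s=\frac{L+\eta}{r},\qquad z=\frac{s(T-1)}{T-s}
\]
therefore satisfy $s<1$, $0<z<1$ and $rz<\sigma$.

Create a new root and $r$ new agents. Each new agent has an option of size $s$ at the new root, taken with probability $z$. She also has $N$ private copies of the $L$-gadget. At the root of each copy she has an option of size $T$, taken with probability $(1-z)/N$. Her expected value is
\[
\frac zs+\frac{1-z}{T}=1.
\]
For large $N$ the old roots keep load at most $\sigma$, and the new root has load $rz<\sigma$. If everybody is served, no new agent is served at an old root, by \eqref{eq:capacity} and $L+T=K$. All of them are thus served at the new root, with total size $rs=L+\eta$.

After finitely many steps we have an $L$-gadget with $L\ge K-1$. Take $N$ copies of it and one final agent. She has an option of size one at each root, taken with probability $1/N$. For large $N$ the load is at most $\sigma$. By \eqref{eq:capacity}, it is impossible to serve everybody.

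Finally, choose $H$ so that every good is worth less than $\min\{\beta,\alpha-1/K\}$ to every agent. Then $V_i^+(A_i)\ge\alpha$ implies that agent $i$ is served. For $\sigma=1$, our fractional allocation is a fractional matching between agents and blocks, and so it is a convex combination of matchings.
\end{proof}

The matching positive result rests on the following theorem.

\begin{theorem}[Marcus, Spielman and Srivastava~{\cite[Theorem 1.4]{MSS}}]\label{thm:mss}
Let $u_1,\dots,u_k$ be independent, finitely supported random vectors in $\mathbb C^m$. Suppose that $\sum_i\E[u_iu_i^*]=I$ and $\E\|u_i\|^2\le\varepsilon$ for all $i$. Then, with positive probability, $\|\sum_i u_iu_i^*\|\le(1+\sqrt\varepsilon)^2$.
\end{theorem}

The conclusion also holds if $\sum_i\E[u_iu_i^*]\preceq I$. Indeed, we can write the difference as a sum of matrices $zz^*$ with $\|z\|^2\le\varepsilon$ and add the vectors $z$ as deterministic ones. Removing them afterwards cannot increase the norm.

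\begin{theorem}\label{thm:main}
For XOS valuations and any fractional allocation of load at most $\sigma$, there is an allocation with
\[
V_i^+(A_i)\ge\frac{\mu_i}{(1+\sqrt\sigma)^2}\qquad\text{for every agent }i.
\]
In particular, load one gives $\mu_i/4$.
\end{theorem}
\begin{proof}
Put $K=(1+\sqrt\sigma)^2$ and ignore agents with $\mu_i=0$.

\emph{Choosing the bundles.} Independently for each $i$, draw $S_i=S$ with probability $x_{i,S}V_i(S)/\mu_i$. Let $w_i$ be the supporting clause of $S_i$, and define $u_i\in\mathbb R^m$ by
\[
u_{ij}=\frac{\sqrt{\mu_i w_{ij}}}{V_i(S_i)}.
\]
Then $\|u_i\|^2=\mu_i/V_i(S_i)$, and so $\E\|u_i\|^2\le\sum_S x_{i,S}\le1$.

Let $D_S$ be the diagonal matrix with ones on $S$ and zeros elsewhere. Since $u_i$ vanishes outside $S_i$, the Cauchy--Schwarz inequality gives $u_iu_i^{\top}\preceq\|u_i\|^2D_{S_i}$. Therefore
\[
\sum_i\E[u_iu_i^{\top}]\preceq\sum_i\sum_S x_{i,S}D_S\preceq\sigma I.
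\]
Apply Theorem~\ref{thm:mss} to the vectors $u_i/\sqrt\sigma$, with $\varepsilon=1/\sigma$. We obtain an outcome in which $\|\sum_i u_iu_i^{\top}\|\le K$. Fix this outcome. The Gram matrix $G_{il}=\langle u_i,u_l\rangle$ has the same nonzero eigenvalues as $\sum_i u_iu_i^\top$, so $\|G\|\le K$.

\emph{Sharing the goods.} The matrix $G$ is symmetric and entrywise nonnegative. Applying the Perron--Frobenius theorem to each irreducible block gives a strictly positive vector $\lambda$ with $(G\lambda)_i\le K\lambda_i$ for all $i$. Define a division by
\[
y_{ij}=\frac{\lambda_iu_{ij}}{\sum_l\lambda_lu_{lj}}\quad\text{if }u_{ij}>0,
\qquad y_{ij}=0\quad\text{otherwise}.
\]
With sums taken over the goods for which $u_{ij}>0$, we have
\[
\sum_j\frac{u_{ij}^2}{y_{ij}}=\frac1{\lambda_i}\sum_j u_{ij}\sum_l\lambda_lu_{lj}=\frac{(G\lambda)_i}{\lambda_i}\le K.
\]
Cauchy--Schwarz now gives $\sum_j u_{ij}^2y_{ij}\ge\|u_i\|^4/K$. Consequently
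\[
\sum_j w_{ij}y_{ij}=\frac{V_i(S_i)^2}{\mu_i}\sum_j u_{ij}^2y_{ij}
\ge\frac{V_i(S_i)^2}{\mu_i}\cdot\frac{\mu_i^2}{K\,V_i(S_i)^2}=\frac{\mu_i}{K}.
\]
Lemma~\ref{lem:round} completes the proof.
\end{proof}

Theorem~\ref{thm:main} transfers any guarantee on expected values to one deterministic outcome. We illustrate this with a guarantee for groups, starting from a pseudo-market in the style of Hylland and Zeckhauser~\cite{HZ}.

\begin{corollary}\label{cor:core}
For XOS valuations and arbitrary entitlements, there is an allocation with the following property. Let $T$ be a nonempty set of agents, and let $x'$ be a fractional allocation to $T$ of load at most $\sum_{i\in T}e_i$. Then some $i\in T$ has $V_i^+(A_i)\ge\mu_i'/4$, where $\mu_i'$ is her expected value in $x'$.
\end{corollary}
\begin{proof}
At prices $p\in[0,1]^m$, let agent $i$ choose a distribution over bundles that maximizes her expected value subject to expected price at most $e_i$. Her set of optimal choices is nonempty and convex. It is upper hemicontinuous in $p$, since the empty bundle costs strictly less than $e_i$. Let an auctioneer choose $p$ to maximize $\sum_j p_j(\ell_j-1)$. Kakutani's theorem gives a fixed point $(x,p)$.

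Total spending $\sum_j p_j\ell_j$ is at most one. A load $\ell_j>1$ would force $p_j=1$, which is therefore impossible. Also, $p_j>0$ implies $\ell_j=1$, so $p(\M)\le1$. Apply Theorem~\ref{thm:main} to $x$.

The total expected price of $x'$ is at most $\sum_{i\in T}e_i$. Some $i\in T$ can therefore afford her part of $x'$, and for her $\mu_i'\le\mu_i$.
\end{proof}

Taking $T=\{i\}$ gives each agent, up to one good, a quarter of the best lottery that uses each good with probability at most $e_i$. Taking all agents gives approximate Pareto optimality.

\section{A Tight $1/2$ Bound for the AnyPrice Share}\label{sec:half}
For the APS the constant doubles. That $1/2$ cannot be beaten is known~\cite{KKM}. The next example shows that neither small goods nor an additional good can help.

\begin{theorem}\label{thm:cex2}
For all $n\ge2$ and $k\ge1$, there are $n$ agents with equal entitlements and a common XOS valuation, in which each good is worth one, such that $\APS_i(1/n)\ge(n-1)k$ and every allocation has an agent with $V_i^+(A_i)\le nk/2+1$.
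\end{theorem}
\begin{proof}
Take $n-1$ blocks of $nk$ goods each, and let
\[
V(A)=\max_B\min\{|A\cap B|,(n-1)k\},
\]
where $B$ ranges over the blocks. Under any prices, the cheapest block costs at most $p(\M)/(n-1)$. Its cheapest $(n-1)k$ goods then cost at most $p(\M)/n$. In any allocation, two agents attain their values on the same block, and one of them holds at most half of it.
\end{proof}

The ratio in this example tends to $n/(2n-2)$ as $k$ grows, and thus to $1/2$ as $n$ grows. The following theorem guarantees $n/(2n-1)$ for equal entitlements.

\begin{theorem}\label{thm:aps}
Let the valuations be XOS. For each $i$, choose $0<c_i\le e_i/(1-e_i)$, and put $\rho_i=c_i(1-e_i)/e_i$. There is an allocation with
\[
V_i^+(A_i)\ge\frac{\APS_i(c_i)}{1+\rho_i}\qquad\text{for every agent }i.
\]
In particular, one can guarantee $\APS_i(e_i)/(2-e_i)$, or $\frac12\APS_i\big(e_i/(1-e_i)\big)$.
\end{theorem}

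We ignore agents with $\APS_i(c_i)=0$. Every other agent holds a claim to a bundle $S_i$, and spreads her entitlement over it in proportion to its supporting clause $w_i$. That is, her \emph{bid} is $q_i=e_iw_i/V_i(S_i)$. Let $X_1,\dots,X_n$ be independent exponential variables of mean one. Following~\cite{LS}, define
\[
y_{ij}=\Pr\Big[q_{ij}X_i>\max_{l\ne i}q_{lj}X_l\Big],\qquad
U_i=\sum_j q_{ij}y_{ij},\qquad
\Phi=\sum_j\E\max_i q_{ij}X_i,
\]
where an empty maximum is zero. Note that $y$ is a division.

\medskip
\noindent\fbox{\parbox{0.96\linewidth}{
\textbf{Algorithm 1.}
\begin{enumerate}
\item Start with $S_i=\M$ for every agent.
\item While some agent has $U_i<e_i/(1+\rho_i)$, set $p=\sum_{l\ne i}q_l$. Replace $S_i$ by her most valuable set of price at most $c_i\,p(\M)$, and update her bid.
\item Apply Lemma~\ref{lem:round} to the clauses $w_i$ and the division $y$.
\end{enumerate}}}
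\medskip

Two lemmas prepare the analysis.

\begin{lemma}[\cite{LS}]\label{lem:marginal}
The difference $\Phi-U_i$ does not depend on the bid of agent $i$.
\end{lemma}
\begin{proof}
Let $Z_j=\max_{l\ne i}q_{lj}X_l$. By memorylessness, $\E\max\{q_{ij}X_i-Z_j,0\}=q_{ij}y_{ij}$. Hence $\Phi-U_i=\sum_j\E Z_j$.
\end{proof}

\begin{lemma}\label{lem:race}
Let $t_1,\dots,t_L>0$ have sum $r$, and let $y=\Pr[X_0>\max_l t_lX_l]$ for independent mean-one exponentials $X_0,\dots,X_L$. For every $\rho\in[0,1]$,
\[
y\ge h(r):=\frac{1+2\rho-r}{(1+\rho)^2}.
\]
\end{lemma}
\begin{proof}
The line $h$ is the tangent at $\rho$ to the convex function $1/(1+r)$, so $h(r)\le1/(1+r)$. For $L\le1$ we have $y=1/(1+r)$. We proceed by induction on $L$.

Let $y^{(l)}$ be the same probability with competitor $l$ removed. Conditioning on the smallest of $X_0,t_1X_1,\dots,t_LX_L$ and using memorylessness gives
\begin{equation}\label{eq:rec}
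y\Big(1+\sum_l\frac1{t_l}\Big)=\sum_l\frac{y^{(l)}}{t_l}.
\end{equation}
Thus $y\ge\gamma$ whenever $\sum_l(y^{(l)}-\gamma)/t_l\ge\gamma$.

If $L=2$ and $r\le1$, take $\gamma=1/(1+r)$. The sum equals
\[
\gamma\Big(\frac1{1+t_1}+\frac1{1+t_2}\Big)\ge\gamma.
\]
In all remaining cases $L+r\ge3\ge1+2\rho$. Take $\gamma=h(r)$. By induction, $y^{(l)}\ge\gamma+t_l/(1+\rho)^2$. The sum is therefore at least $L/(1+\rho)^2\ge\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aps}]
By the definition of the APS, every bundle claimed by agent $i$ is worth at least $\APS_i(c_i)$. Consider a step in which she moves. Her new bundle has price
\[
p(S_i)\le c_i(1-e_i)=\rho_ie_i.
\]
Apply Lemma~\ref{lem:race} to each good with $q_{ij}>0$, using the positive ratios $q_{lj}/q_{ij}$ as the numbers $t_l$. Multiplying by $q_{ij}$ and summing shows that, after the move,
\[
U_i\ge\frac{(1+2\rho_i)e_i-p(S_i)}{(1+\rho_i)^2}\ge\frac{e_i}{1+\rho_i}.
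\]
So $U_i$ strictly increases, and by Lemma~\ref{lem:marginal} so does $\Phi$. There are finitely many states, and hence the loop ends. At that point
\[
\sum_j w_{ij}y_{ij}=\frac{V_i(S_i)\,U_i}{e_i}\ge\frac{\APS_i(c_i)}{1+\rho_i}
\]
for every agent. Lemma~\ref{lem:round} gives the allocation.
\end{proof}

A \emph{share} is a function $s(V,e)$ of an agent's own valuation and entitlement. It is \emph{feasible} if, in every XOS instance, some allocation gives all agents their shares. Theorem~\ref{thm:aps} extends the guarantee of~\cite{BF} to XOS valuations, up to one good.

\begin{corollary}
There is an allocation with $V_i^+(A_i)\ge s(V_i,e_i)/2$ for every agent $i$ and every feasible share $s$.
\end{corollary}
\begin{proof}
As in~\cite{BF}, consider $k=\lfloor1/e_i\rfloor$ copies of agent $i$, and give any remaining entitlement to one further agent. Feasibility yields $k$ disjoint sets, each worth at least $s(V_i,e_i)$. Under any prices, one of them costs at most $p(\M)/k$. Since $1/k\le e_i/(1-e_i)$, we have $s(V_i,e_i)\le\APS_i(e_i/(1-e_i))$.
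\end{proof}

\section{Allocation for the Restricted Case}
Farhadi \emph{et al.}~\cite{FGH} proposed bounding the value of each good by the share of the agent. A restriction of this kind makes our guarantees purely multiplicative.

\begin{corollary}
Let the valuations be XOS, and let $\beta>0$.
\begin{enumerate}
\item Consider a fractional allocation of load at most one. If $V_i(\{j\})\le\beta\mu_i$ for all $i,j$, some allocation gives every agent at least $(1/4-\beta)\mu_i$.
\item If $V_i(\{j\})\le\beta\APS_i(e_i)$ for all $i,j$, some allocation gives every agent at least $(1/2-\beta)\APS_i(e_i)$.
\end{enumerate}
For no $\beta>0$ is a ratio above $1/4$ in the first statement, or above $1/2$ in the second, always attainable.
\end{corollary}
\begin{proof}
XOS valuations are subadditive, so $V_i(A)\ge V_i^+(A)-\max_jV_i(\{j\})$. The guarantees follow from Theorems~\ref{thm:main} and~\ref{thm:aps}. The last sentence follows from Theorems~\ref{thm:cex} and~\ref{thm:cex2}.
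\end{proof}

\section{Discussion}
For additive agents, passing from a lottery to a deterministic allocation costs one good. For XOS agents it costs one good and, in the worst case, exactly a factor of four. For the AnyPrice share, under any entitlements, the factor is exactly two.

Three questions remain. First, Theorem~\ref{thm:main} is existential, and we do not give an efficient algorithm attaining its constant. Second, we do not know whether $1/2$ of the APS can be guaranteed without the additional good. Third, both proofs use additive clauses, and neither determines the optimal ratio for general subadditive valuations.

\end{document}
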